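\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Flat bands and the IDOS of perturbed magnetic operators]{Flat bands and the IDOS of periodically perturbed magnetic operators}
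\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the jumps of the integrated density of states of the two-dimensional Landau Hamiltonian perturbed by a bounded periodic potential with rational flux $\eta$ per cell. We prove that every flat band has Chern number $0$ or $1$. In the first case it contains at most half of the states of a Landau level. In the second case the eigenvalue equation is integrable by Laplace's method, and the potential is real-analytic outside a discrete set. It follows that for $\eta\leqslant2$ a non-constant smooth potential of mean zero leaves no eigenvalue below the second Landau level, and no eigenvalue at all unless it is real-analytic. For bounded potentials the same holds when $\eta\leqslant1$. Both thresholds are sharp. In particular, for every $\eta>2$ we construct an infinite-dimensional family of small analytic potentials with an exactly flat band, whose energy is not tied to a Landau level.
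\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The aim of this work is to find out which discontinuities can occur in the \emph{integrated density of states} (IDOS) of the two-dimensional Landau Hamiltonian perturbed by a \emph{periodic potential}. In \cite{BD}, Belmonte and De Nittis wrote the trace per unit volume of perturbed magnetic operators as a Dixmier trace, with the study of the IDOS in view. The most basic question about this function is whether it is continuous. Without the potential it is a staircase, with one step for each Landau level. Without the magnetic field it is continuous, by a theorem of Thomas \cite{Tho}. When both are present, it was expected that a non-constant potential broadens every Landau level into absolutely continuous spectrum (see \cite{Klo}). We will show that the answer is governed by the magnetic flux, and we will locate the exact thresholds.

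\medskip

Our first ingredient is the operator
\[
H\;:=\;H_B+V\;,\qquad H_B\;:=\;\Big(-i\partial_1+\tfrac B2x_2\Big)^2+\Big(-i\partial_2-\tfrac B2x_1\Big)^2
\]
on $L^2(\R^2)$. Here $B>0$, and $V$ is real, bounded and periodic with respect to a lattice $\Gamma$. The mean of $V$ is denoted by $\E[V]$. The \emph{Landau levels} are the eigenvalues $B,3B,5B,\ldots$ of $H_B$. The \emph{flux} is $\eta:=B|\Gamma|/2\pi$, where $|\Gamma|$ is the area of a cell. For rational $\eta$, Floquet theory shows that the spectrum is absolutely continuous apart from possible eigenvalues of infinite multiplicity, the \emph{flat bands} \cite{Klo,Kuc}.

\medskip

The second ingredient is a pair of numbers attached to an eigenvalue $E$. One is the jump of the IDOS, measured in Landau levels:
\[
\rho(E)\;:=\;\frac{2\pi}{B}\,\mathcal{T}_{\rm u.v.}\big(\chi_{\{E\}}(H)\big)\;,
\]
where $\mathcal{T}_{\rm u.v.}$ is the trace per unit volume. This is the normalization of the canonical trace in \cite{BD}. The other, defined for rational $\eta$, is the \emph{Chern number} $\Ch(E)\in\Z$ of the flat band. Its definition in Section \ref{sec:zone} allows the flat band to meet other bands. A Landau level has $\rho=\Ch=1$.

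\medskip

Set $z:=x_1+ix_2$. We call the equation $(H-E)\psi=0$ \emph{Laplace integrable} if there are functions $\psi_0,\ldots,\psi_n$, not all zero, such that $\sum_j\psi_j\,g^{(j)}(z)$ is a solution for every holomorphic $g$. This is the classical form of the solutions of an equation whose sequence of Laplace transformations terminates \cite{Dar}. We can now state the first main result.

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $\eta=p/q$ in lowest terms, and let $E$ be an eigenvalue of $H$. Then $\Ch(E)\in\{0,1\}$, and there is an integer $s\geqslant0$ with the following properties.
\begin{itemize}
\item[(i)] If $\Ch(E)=0$, then $\rho(E)=s/\eta\leqslant1/2$. The inequality is strict if $V\in C^\infty$.
\item[(ii)] If $\Ch(E)=1$, then $\rho(E)=1-s/\eta$. The equation $(H-E)\psi=0$ is Laplace integrable, and $V$ is real-analytic outside a discrete set.
\end{itemize}
In case {\rm(ii)} the following are equivalent: $\rho(E)=1$; $V\in C^\infty$; $V$ is real-analytic on $\R^2$. If they hold, then
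\begin{equation}\label{eq:energy}
E\;=\;\E[V]+(2\nu+1)B\;,\qquad \nu\in p^{-1}\Z\;,
\end{equation}
and $\nu\geqslant1$ unless $V$ is the constant $E-B$.
\end{theorem}

Thus, for a smooth potential, a jump of the IDOS is either a full Landau level or less than half of one. Since $\rho(E)>0$, one reads off the next statement.

\begin{corollary}\label{cor:ac}
Let $\eta$ be rational. Assume either that $\eta\leqslant1$, or that $\eta\leqslant2$ and $V\in C^\infty$. If $V$ is not constant, the spectrum of $H$ below $\E[V]+3B$ is purely absolutely continuous. If $V$ is not real-analytic, the whole spectrum is purely absolutely continuous.
\end{corollary}

The second main result shows that the picture changes as soon as the flux exceeds $2$.

\begin{theorem}[Flexibility]\label{thm:flex}
Let $\Gamma$ be any lattice with $\eta>2$, rational or not. There is an infinite-dimensional space $\mathcal{V}$ of real-valued, real-analytic periodic functions, which contains no non-zero constant and on which $\E$ does not vanish identically, with the following property. For every $V_0\in\mathcal{V}$ and every sufficiently small $t\in\R$ there is a real-valued, real-analytic periodic potential $V_t$ with
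\[
\|V_t-tV_0\|_\infty=O(t^2)\;,\qquad \E[V_t]=t\,\E[V_0]\;,
\]
such that $H_B+V_t$ has the eigenvalue $B$, with an eigenfunction satisfying
\[
\psi(x)\;=\;(1+o(1))\;|x|^{-\E[V_t]/B}\,e^{-B|x|^2/4}\;,\qquad|x|\to\infty\;.
\]
\end{theorem}

After subtracting the mean, every energy close to $B$ is the energy of a flat band for a small, non-constant, analytic potential of mean zero. For rational $\eta\in(2,4]$, Theorem \ref{thm:rigid} forces $\Ch=0$ and $\rho=1/\eta$ in these examples. Hence the constant $1/2$ in (i) cannot be lowered. The last result provides examples for case (ii), and shows that the threshold $\eta=1$ is sharp too.

\begin{theorem}\label{thm:liou}
Let $\eta>1$ be rational, and let $\alpha>0$ satisfy $\eta\pm\alpha\notin2\Z$. There is a continuous periodic $V$ with $\E[V]=0$ for which $E=3B+2B\alpha/\eta$ is an eigenvalue. If $\alpha\in\N$, then $V$ is real-analytic and $\rho(E)=1$. Otherwise $V$ is of class $C^l$ for all integers $l<2\alpha$, it is not $C^\infty$, and $\rho(E)=1-1/\eta$.
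\end{theorem}

For instance, $\eta=2$ and $\alpha=1$ give a fully degenerate level at $E=4B$, in the middle of a Landau gap. The theorem also shows that no finite order of smoothness can replace $C^\infty$ in Theorem \ref{thm:rigid}.

\medskip

The proof of Theorem \ref{thm:rigid} occupies Sections \ref{sec:zone}--\ref{sec:rigid}. As in \cite{Tho}, we continue the quasi-momentum to $\C^2$, but we do not try to invert the operator there. We follow instead the growth of its kernel and of its cokernel. The Chern number bounds this growth from below, through an inequality of Wirtinger type. A reduction to $p\times p$ matrices bounds it from above, and the comparison leaves only the two cases of the theorem. Theorem \ref{thm:flex} is proved in Section \ref{sec:flex}. Its threshold is the critical density for Gaussian frames in a magnetic field of strength $2B$. Theorem \ref{thm:liou} is obtained in Section \ref{sec:liou} from a singular Liouville equation. Two technical lemmas are collected in Appendix \ref{app}.

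\medskip

Let us compare these results with the literature. Klopp \cite{Klo} proved absolute continuity for \emph{generic} periodic potentials at rational flux. The closest results are due to Danilov. In \cite{Dan1} he treated the fluxes $\eta=1/q$ and potentials in $L^2_{\rm loc}$ of mean zero. He showed that eigenvalues can then occur only at Landau levels, and only for smooth potentials. For bounded potentials this is contained in the case $p=1$ of Theorem \ref{thm:rigid}. Theorems \ref{thm:flex} and \ref{thm:liou} show that neither conclusion extends to general flux. In \cite{Dan2} he constructed non-constant potentials of mean zero for which a prescribed higher Landau level remains an eigenvalue. Novikov and Veselov \cite{NV} had used Laplace transformations to produce periodic magnetic operators with a degenerate excited level. Section \ref{sec:liou} follows their idea and adds conical singularities. Flat bands of size $1-1/\eta$ are classical for point interactions \cite{Gei}. Theorem \ref{thm:flex} can be seen as a crystalline counterpart of the absence of tunneling between two magnetic wells found by Fefferman, Shapiro and Weinstein \cite{FSW}.

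\medskip

One question is left open. Our proof of rigidity needs Floquet theory, and we do not know whether the same alternative holds at irrational flux, or for the general homogeneous potentials of \cite{BD}.

\section{The complex Brillouin zone}\label{sec:zone}

After a dilation we can assume that $B=2$, so that $|\Gamma|=\pi\eta$. We identify $\R^2$ with $\C$, write $\dd A$ for the area element, and set
\[
a:=\bar\partial+\frac z2\;,\qquad a^*:=-\partial+\frac{\bar z}2\;,\qquad W:=\frac{V+2-E}4\;.
\]
Then $[a,a^*]=1$ and $H-E=4(a^*a+W)$. Formula \eqref{eq:energy} reads $\nu=-\E[W]$. Let
\[
e_\xi(z):=e^{\bar\xi z-\xi\bar z}\;,\qquad (t_\gamma\psi)(z):=e_{\gamma/2}(z)\,\psi(z-\gamma)\;.
\]
The magnetic translations $t_\gamma$, $\gamma\in\Gamma$, commute with $a$, $a^*$ and $W$.

\medskip

Until the end of Section \ref{sec:rigid} we assume that $\eta=p/q$ and that $E$ is an eigenvalue. Let $\gamma_1,\gamma_2$ be a basis of $\Gamma$, and let $\Gamma':=\Z q\gamma_1+\Z\gamma_2$. Let $\Hi$ be the space of locally square integrable functions fixed by $t_{q\gamma_1}$ and $t_{\gamma_2}$, with the $L^2$-norm of a cell of $\Gamma'$. The kernel of $a$ in $\Hi$ is a space of theta functions of dimension $p$. On $\Hi$ we consider the entire family of elliptic operators of index zero
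\[
h(\kappa,\lambda)\;:=\;(a^*+\lambda)(a+\kappa)+W\;,\qquad(\kappa,\lambda)\in\C^2\;.
\]
It satisfies $h(\kappa,\lambda)^*=h(\bar\lambda,\bar\kappa)$. For $\xi\in\Gamma'/p$, multiplication by $e_\xi$ is unitary on $\Hi$ and conjugates $h(\kappa,\lambda)$ to $h(\kappa+\xi,\lambda+\bar\xi)$. We fix a cell $F$ of $\Gamma'/p$. Its area is $\pi/p$. Throughout,
\[
k\;:=\;\lambda-\bar\kappa\;.
\]
The real quasi-momenta are given by $k=0$, and $a^*a+W$ is the direct integral of the operators $h(\kappa,\bar\kappa)$ over $F$.

\medskip

We will use Grushin problems \cite{SZ}. Suppose that $R_-:\C^n\to\Hi$ and $R_+:\Hi\to\C^n$ are such that the following inverse exists:
\begin{equation}\label{eq:grushin}
\begin{pmatrix}h&R_-\\R_+&0\end{pmatrix}^{-1}=\begin{pmatrix}S&S_+\\S_-&T\end{pmatrix}.
\end{equation}
Then $R_+:\ker h\to\ker T$ is an isomorphism with inverse $S_+$, and $R_-^*:\ker h^*\to\ker T^*$ is an isomorphism with inverse $S_-^*$. Near any point one can choose constant $R_\pm$, and then $T$ is holomorphic. Consequently $\dim\ker h$ takes its minimal value $m$ outside a proper analytic subset of $\C^2$. This subset meets the plane $k=0$ in a null set, so that
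\[
m\geqslant1\;,\qquad\rho(E)=m/p\;.
\]

For an $n\times n$ matrix $T$, let $\adj T$ be the endomorphism of $\wedge^m\C^n$ which is polynomial in $T$ and equals $\det T\cdot\wedge^mT^{-1}$ for invertible $T$. Its entries are, up to signs, the minors of size $n-m$. It vanishes if $\dim\ker T>m$. If $\dim\ker T=m$, its range is the line $\wedge^m\ker T$, and the range of its adjoint is $\wedge^m\ker T^*$.

\begin{lemma}\label{lem:plucker}
There is an entire function $\Xi:\C^2\to\wedge^m\Hi$ with a discrete set of zeros which, outside this set, spans $\wedge^m\mathcal K$ for a holomorphic bundle $\mathcal K\subseteq\ker h$ of rank $m$.
\end{lemma}
\proof
Locally, take constant $R_\pm$ and a column of $\adj T$ which is not identically zero. Divide it by the greatest common divisor of its components, and apply $\wedge^mS_+$. The result has isolated zeros and spans $\wedge^m\ker h$ at generic points. By continuity it is a product of $m$ elements of $\ker h$ everywhere. By Hartogs' theorem, two such local functions differ by a holomorphic factor without zeros. They can be glued, since holomorphic line bundles on $\C^2$ are trivial.
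\qed

\medskip

Let us introduce the plurisubharmonic functions
\[
v(\kappa,\lambda):=\log\|\Xi(\kappa,\lambda)\|\;,\qquad v^*(\kappa,\lambda):=v(\bar\lambda,\bar\kappa)\;,
\]
and the densities $\beta_1:=2\partial_\kappa\partial_{\bar\kappa}v\geqslant0$ and $\beta_2:=2\partial_\lambda\partial_{\bar\lambda}v\geqslant0$. The form $\frac i\pi\partial\bar\partial v$ is the Chern form of $\det\mathcal K^*$. This form and the zero set of $\Xi$ are invariant under $\Gamma'/p$. So, for $k$ outside a discrete set, the torus $\{(\kappa,\bar\kappa+k)\}/(\Gamma'/p)$ contains no zero of $\Xi$. The integral of the Chern form over this torus is the integer
\begin{equation}\label{eq:chern}
\Ch\;:=\;\frac1\pi\int_F(\beta_1-\beta_2)(\kappa,\bar\kappa+k)\dd A(\kappa)\;.
\end{equation}
It does not depend on $k$, because the complement of a discrete set is connected. This is our definition of $\Ch(E)$. For an isolated flat band one can take $k=0$, which gives the usual Chern number. For the bundle $\ker(a+\kappa)$ one can take $\|\Xi\|^2=e^{p|\kappa|^2}$, so its Chern number is $1$.

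The next result is the Diophantine equation of \cite{TKNN,DAZ}.

\begin{lemma}\label{lem:tknn}
One has $m-p\Ch\in q\Z$.
\end{lemma}
\proof
Fix an admissible $k$. Multiplication by $e_{-\kappa}$ turns $h(\kappa,\bar\kappa+k)$ into $(a^*+k)a+W$, acting on functions with $t_{q\gamma_1}\psi=e^{i\theta_1}\psi$ and $t_{\gamma_2}\psi=e^{i\theta_2}\psi$. The angles $\theta_1,\theta_2$ are coordinates on the torus. The operator $t_{\gamma_1}$ preserves $\mathcal K$ and $\ker a$, and shifts $\theta_2$ by $\pm2\pi\eta$. The line bundle $\det\mathcal K\otimes(\det\ker a)^{-\Ch}$ is trivial, so $t_{\gamma_1}$ acts on it through a continuous function without zeros. Since $t_{\gamma_1}^q=t_{q\gamma_1}$, the product of $q$ translates of this function in $\theta_2$ equals $e^{i(m-p\Ch)\theta_1}$. Now compare the winding numbers in $\theta_1$.
\qed

\medskip

For a function $f$ of $(\kappa,\lambda)$, let $\Av_R[f]$ be the average of $f(\kappa,\bar\kappa+k)$ over $\kappa\in F$ and over the circle $|k|=R$.

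\begin{lemma}\label{lem:jensen}
One has $\Av_R[v]\geqslant\Av_0[v]>-\infty$, and
\begin{equation}\label{eq:jensen}
\Av_R[v^*]-\Av_R[v]\;=\;\tfrac12\,p\Ch\,R^2+{\rm const}\;.
\end{equation}
\end{lemma}
\proof
The function $\|\Xi(\kappa,\bar\kappa)\|^2$ is real-analytic with isolated zeros, so $\Av_0[v]$ and $\Av_0[v^*]$ are finite. Let $\bar\beta_j(k)$ be the mean of $\beta_j(\kappa,\bar\kappa+k)$ over $F$. Jensen's formula on almost every line $\kappa={\rm const}$ gives
\begin{equation}\label{eq:jensen2}
\Av_R[v]\;=\;\Av_0[v]+\frac1\pi\int_{|k|<R}\log\frac R{|k|}\;\bar\beta_2(k)\dd A(k)\;.
\end{equation}
The same formula holds for $v^*$, with $\bar\beta_1(-k)$ in place of $\bar\beta_2(k)$. By \eqref{eq:chern}, $\bar\beta_1-\bar\beta_2=p\Ch$ almost everywhere.
\qed

\section{The effective Hamiltonian}\label{sec:eff}

In this section we reduce $h$ to a $p\times p$ matrix for large $|k|$, and we use this matrix to estimate $v$ and $v^*$. All estimates are uniform in $\kappa\in F$.

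\medskip

The operator $(U_\kappa\psi)(z):=e_{\kappa/2}(z)\psi(z+\kappa)$ is unitary on $\Hi$ and equals $\exp(\bar\kappa a-\kappa a^*)$. It satisfies $U_\kappa^*(a+\kappa)U_\kappa=a$ and $U_\kappa^*WU_\kappa=W(\cdot-\kappa)$. Fix an isometry $I(0)$ of $\C^p$ onto $\ker a$. Then
\[
I(\kappa)\;:=\;U_\kappa I(0)\;=\;e^{-|\kappa|^2/2}e^{-\kappa a^*}I(0)
\]
is an isometry onto $\ker(a+\kappa)$. From now on we take
\[
R_+:=I(\kappa)^*\;,\qquad R_-:=I(\bar\lambda)\;,\qquad M(\lambda):=R_-^*WR_-\;.
\]
The matrix $M(\lambda)=I(0)^*W(\cdot-\bar\lambda)I(0)$ is smooth and periodic in $\lambda$, and its mean is $\E[W]$ times the identity.

\begin{proposition}\label{prop:eff}
There is $k_0$ such that the inverse \eqref{eq:grushin} exists on $\mathcal U:=\{|k|>k_0\}$. In particular $m\leqslant p$. Moreover:
\begin{itemize}
\item[(i)] $S_\pm=R_\pm^*+O(|k|^{-1})$ and $T=O(1)$;
\item[(ii)] $\partial_{\bar\lambda}T=AT$, where
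\begin{equation}\label{eq:A}
A\;:=\;-S_-\partial_{\bar\lambda}R_-\;=\;-\frac\lambda2+\frac{M(\lambda)}{\bar k}+O(|k|^{-2})\;;
\end{equation}
\item[(iii)] if $W\in C^\infty$, then $T=O(|k|^{-N})$ for every $N$.
\end{itemize}
\end{proposition}
\proof
(i) Let $h_0$ be the operator $h$ with $W=0$. Its kernel is $\Ran R_+^*$, and the orthogonal complement of its range is $\Ran R_-$. It is unitarily equivalent to $(a^*+k)a$. Let $a^{-1}:=a^*(aa^*)^{-1}$. In the eigenbasis of $a^*a$ one sees that $\|a^{-1}\|\leqslant1$ and $\|a^{-1}a^*\|\leqslant1$. Let $\psi\perp\ker a$ and $f:=(a^*+k)a\psi$. The commutation relation gives $\|a\psi\|\leqslant\|f\|$. Since $k\psi=a^{-1}f-a^{-1}a^*a\psi$, we get $|k|\,\|\psi\|\leqslant2\|f\|$. So the Grushin problem for $h_0$ is invertible, with $T=0$, $S_\pm=R_\pm^*$ and $\|S\|\leqslant2/|k|$. A Neumann series in $W$ proves (i).

(ii) The first identity follows by differentiating \eqref{eq:grushin}, because $h$ and $R_+$ are holomorphic in $\lambda$. From $\partial_{\bar\lambda}R_-=(\frac\lambda2-(a^*+\lambda))R_-$ and $S_-R_-=1$ we obtain $A=-\frac\lambda2+S_-(a^*+\lambda)R_-$. We also have $(a+\kappa)R_-=-\bar kR_-$ and $S_-h=-TR_+$. Therefore
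\[
\bar k\,S_-(a^*+\lambda)R_-\;=\;S_-WR_-+TR_+R_-\;.
\]
Since $\|R_+R_-\|=e^{-|k|^2/2}$, the right-hand side is $M+O(|k|^{-1})$.

(iii) Write $a_\kappa:=a+\kappa$, so that $h=k\,a_\kappa+a_\kappa^*a_\kappa+W$. Given $w\in\C^p$, set $\psi_0:=I(\kappa)w$ and $\psi_{j+1}:=-a_\kappa^{-1}(a_\kappa^*a_\kappa+W)\psi_j$. These functions are smooth by ellipticity, and they do not depend on $k$. The sum $\psi:=\sum_{j\leqslant N}k^{-j}\psi_j$ satisfies $R_+\psi=w$ and $h\psi=O(|k|^{-N})$. Finally, $Tw=-S_-h\psi$.
\qed

\medskip

On $\mathcal U$ we introduce the vector and the covector
\[
x\;:=\;(\wedge^mR_+)\,\Xi(\kappa,\lambda)\;,\qquad y\;:=\;\Xi(\bar\lambda,\bar\kappa)^*\,(\wedge^mR_-)\;.
\]
The operators $R_+$ and $R_-^*$ are uniformly bounded below on $\ker h$ and on $\ker h^*$, respectively. Hence
\begin{equation}\label{eq:xy}
\log\|x\|=v+O(1)\;,\qquad\log\|y\|=v^*+O(1)\;.
\end{equation}
Let $A^{(m)}$ be the derivation induced by $A$ on $\wedge^m\C^p$. We claim that
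\begin{equation}\label{eq:dbar}
\partial_{\bar\lambda}x=0\;,\qquad\partial_{\bar\lambda}y=-yA^{(m)}\;.
\end{equation}
The first equation is clear. For the second, note that $\Xi(\bar\lambda,\bar\kappa)^*$ is locally a product of $m$ holomorphic functionals $\phi$ with $\phi h=0$. From $hS+R_-S_-=1$ one gets $\phi=\phi R_-S_-$, and so $\partial_{\bar\lambda}(\phi R_-)=-(\phi R_-)A$.

\begin{proposition}\label{prop:growth}
There is $C$ such that, for almost all large $R$,
\begin{align}
\Av_R[v^*]\;&\geqslant\;\tfrac12mR^2-C\log R\;,\label{eq:lower}\\
\Av_R[v]+\Av_R[v^*]\;&\leqslant\;\tfrac12pR^2+C\log R+\Av_R\big[\log\|\adj T\|\big]\;.\label{eq:upper}
\end{align}
\end{proposition}
\proof
We work on the lines $\kappa={\rm const}$ on which $x$ and $y$ have no zeros and $\adj T\not\equiv0$. This excludes a null set of $\kappa$. In this proof $\partial$ and $\bar\partial$ refer to $\lambda$.

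By Fourier series there is a smooth periodic matrix $M_1$ with $\bar\partial M_1=M-\E[W]$. After increasing $k_0$, the covector $\tilde y:=y\,\wedge^m(1+M_1/\bar k)$ has a norm comparable to that of $y$. By \eqref{eq:A} and \eqref{eq:dbar},
\begin{equation}\label{eq:ytilde}
\bar\partial\tilde y\;=\;m\Big(\frac\lambda2-\frac{\E[W]}{\bar k}\Big)\tilde y+O(|k|^{-2})\,\|\tilde y\|\;.
\end{equation}
Let $Q$ be the orthogonal projection onto $\tilde y^\perp$, and let $b:=\langle\tilde y,\bar\partial\tilde y\rangle/\|\tilde y\|^2$. Scalar products are linear in the second argument. For any smooth vector function without zeros one has the identity
\[
\partial\bar\partial\log\|\tilde y\|\;=\;\re\partial b+\frac{\|Q\,\partial\tilde y\|^2-\|Q\,\bar\partial\tilde y\|^2}{2\|\tilde y\|^2}\;.
\]
By \eqref{eq:ytilde} the right-hand side is at least $\re\partial b-C|k|^{-4}$, and $b=m\lambda/2+O(|k|^{-1})$. Lemma \ref{lem:av} and \eqref{eq:xy} give \eqref{eq:lower}.

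The properties of $\adj$ imply that $\adj T=\delta\cdot x\otimes y$ for a smooth scalar function $\delta$. From $\bar\partial T=AT$ one obtains $\bar\partial\adj T=\adj T\,(\Tr A-A^{(m)})$. Together with \eqref{eq:dbar} this gives $\bar\partial\delta=(\Tr A)\,\delta$. Locally on each line, $\delta$ is therefore a holomorphic function times $e^f$, where $\bar\partial f=\Tr A$. It follows that, as distributions,
\[
\partial\bar\partial\log|\delta|\;\geqslant\;\re\partial\Tr A\;,\qquad\Tr A=-p\lambda/2+O(|k|^{-1})\;.
\]
To apply Lemma \ref{lem:av} we need $\log|\delta|\in L^1_{\rm loc}(\mathcal U)$. Near a given point, freeze $R_\pm$ and mark the resulting holomorphic objects with a tilde. The resolvent identity gives
\[
T\big(1+(R_+-\tilde R_+)\tilde S_+\big)\;=\;\big(1-S_-(R_--\tilde R_-)\big)\tilde T\;.
\]
So $\log\|\adj T\|$ differs locally by a bounded function from the plurisubharmonic function $\log\|\adj\tilde T\|\not\equiv-\infty$. Now Lemma \ref{lem:av} gives $\Av_R[\log|\delta|]\geqslant-\frac12pR^2-C\log R$, which is \eqref{eq:upper} in view of \eqref{eq:xy}.
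\qed

\section{The rigidity of flat bands}\label{sec:rigid}

We now have all the tools needed for the first main result.

\proof[Proof of Theorem \ref{thm:rigid}]
\emph{Step 1: the two cases.} Lemma \ref{lem:jensen} and \eqref{eq:lower} give
\[
\Av_R[v]+\Av_R[v^*]\;\geqslant\;\tfrac12\max\{p\Ch,\;2m-p\Ch\}\,R^2-C\log R\;.
\]
We compare this with \eqref{eq:upper}, using $\|\adj T\|\leqslant\|T\|^{p-m}$. Since $T$ is bounded,
\begin{equation}\label{eq:key}
\max\{p\Ch,\;2m-p\Ch\}\;\leqslant\;p\;.
\end{equation}
If $W$ is smooth and $m<p$, the last term of \eqref{eq:upper} is smaller than $-N\log R$ for every $N$ and large $R$, by Proposition \ref{prop:eff}(iii). In that case the inequality \eqref{eq:key} is strict.

Since $m\geqslant1$, we conclude that $\Ch\in\{0,1\}$. If $\Ch=0$, then $2m\leqslant p$, with strict inequality for smooth $W$. If $\Ch=1$ and $W$ is smooth, then $m=p$. The formulas for $\rho=m/p$ follow from Lemma \ref{lem:tknn}. In the rest of the proof $\Ch=1$.

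\smallskip

\emph{Step 2: polynomial solutions.} By \eqref{eq:jensen} and \eqref{eq:upper}, $\Av_R[v]\leqslant C\log R$. By \eqref{eq:jensen2}, $\bar\beta_2$ is then integrable. So for almost every $\kappa$ the entire function $\Xi(\kappa,\cdot)$ has no zeros, and the circle means of its logarithmic norm are $O(\log R)$. Fix such a $\kappa$.

Choose a functional $l$ with $l(\Xi)\not\equiv0$. By Jensen's formula $l(\Xi)$ has finitely many zeros, so it is a polynomial times $e^g$ with $g$ entire. The subharmonic function $\log\|e^{-g}\Xi\|$ is bounded below near infinity, and its circle means are $O(\log R)$. Hence $e^{-g}\Xi$ is a polynomial in $\lambda$. It follows that $\mathcal K(\kappa,\cdot)$ extends to a subbundle of a trivial bundle of finite rank over the Riemann sphere. By the Birkhoff--Grothendieck theorem it has a basis of polynomial sections $\Psi_1,\ldots,\Psi_m$, of degrees $n_1,\ldots,n_m\geqslant0$, whose leading coefficients are linearly independent.

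Let $\Psi=\sum_{j=0}^n\lambda^j\psi_j$ be one of these sections, and set $\psi_{-1}:=0$. The equation $h\Psi=0$ means that
\begin{equation}\label{eq:chain}
a_\kappa\psi_n=0\;,\qquad(a^*a_\kappa+W)\psi_j+a_\kappa\psi_{j-1}=0\quad(0\leqslant j\leqslant n)\;.
\end{equation}
It also means that $e^{\kappa\bar z-\lambda z}\Psi$ is annihilated by $a^*a+W$ for every $\lambda$. Finite sums of the exponentials $e^{-\lambda z}$ realize any finite jet of a holomorphic function at a point. Therefore $e^{\kappa\bar z}\sum_j(-1)^j\psi_j\,g^{(j)}$ is a solution for every holomorphic $g$. This is Laplace integrability.

\smallskip

\emph{Step 3: analyticity.} The zeros of $\psi_n\in\ker a_\kappa$ form a discrete set. If $n=0$, then \eqref{eq:chain} gives $W=0$. Let $n\geqslant1$. Outside the zeros of $\psi_n$, the equation with $j=n$ gives
\[
W\;=\;-\,(a_\kappa\psi_{n-1})/\psi_n\;.
\]
By elliptic regularity, the $\psi_j$ have two more derivatives than $W$ in $L^r_{\rm loc}$ for $1<r<\infty$. Iterating this, one finds that they are smooth there. Insert the expression for $W$ in the equations with $j<n$. The result is a semilinear system for $\psi_0,\ldots,\psi_{n-1}$, with the Laplacian as principal part and with analytic nonlinearity. Its smooth solutions are real-analytic \cite{Mor}. So $W$ is real-analytic wherever $\psi_n\neq0$.

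If $m=p$, the leading coefficients of $\Psi_1,\ldots,\Psi_p$ span $\ker a_\kappa=U_\kappa\ker a$. A given point is a common zero of this space only for a discrete set of $\kappa$. Hence $W$ is real-analytic everywhere. With Step 1, this proves the equivalence of the three conditions in the theorem.

\smallskip

\emph{Step 4: the energy.} Let $m=p$. On $\mathcal U$ the kernel of $h$ is then a bundle of rank $p$, so $\Xi$ has no zeros there. The functions $x$ and $y$ are scalars without zeros, and $y(\kappa,\lambda)=\overline{x(\bar\lambda,\bar\kappa)}$. The set $\mathcal U$ is homotopic to a circle $|k|=R$, and $(\kappa,\lambda)\mapsto(\bar\lambda,\bar\kappa)$ sends $k$ to $-k$. So if $x$ has winding number $d$, then $y$ has winding number $-d$. On a line as in Step 2, $x$ is an entire function without zeros times the polynomial $\det(R_+\Psi_1,\ldots,R_+\Psi_p)$. Hence $d=n_1+\cdots+n_p$.

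Since $x$ is holomorphic in $\lambda$, we get $\Av_R[v]=d\log R+O(1)$. For $y$ we write $k=Re^{i\theta}$ and use
\[
2e^{-i\theta}\partial_{\bar\lambda}=\partial_R+iR^{-1}\partial_\theta\;,\qquad\partial_{\bar\lambda}\log y=-\Tr A\;.
\]
The function $\Tr M(\bar\kappa+k)$ is $\Gamma'/p$-periodic in $\kappa$, with mean $p\,\E[W]$. So \eqref{eq:A} gives
\[
\frac{\dd}{\dd R}\Av_R\big[\log|y|\big]\;=\;pR-\frac{d+2p\,\E[W]}R+O(R^{-2})\;.
\]
Comparing the logarithmic terms in \eqref{eq:jensen}, we find $d=-p\,\E[W]=p\nu$. This proves \eqref{eq:energy}. If $W\not\equiv0$, then all $n_i\geqslant1$ by Step 3, and so $\nu\geqslant1$.
\qed

\section{Relation with Gaussian frames}\label{sec:flex}

In this section we prove Theorem \ref{thm:flex}. Thus $\eta>2$ is arbitrary, and we take $E=B=2$, so that $V=4W$. For $\psi=e^{-|z|^2/2}u$ the eigenvalue equation becomes
\begin{equation}\label{eq:u}
\D\bar\partial u+Wu=0\;,\qquad\D:=\bar z-\partial\;.
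\end{equation}
The operator $\D$ is the creation operator for the \emph{doubled} magnetic field. Its cokernel in $L^2(\C)$ is the range of the orthogonal projection
\[
(\Pi f)(z):=\frac2\pi\int\phi_w(z)f(w)\dd A(w)\;,\qquad\phi_w(z):=e^{2z\bar w-|z|^2-|w|^2}\;.
\]
The functions $\Ran\Pi$ are the square integrable products of $e^{-|z|^2}$ with entire functions. One has $\Pi\D=0$ and $\Pi e_\xi=2\phi_\xi$. We will solve \eqref{eq:u} modulo $\Ran\Pi$, and then choose $W$ so that the obstruction $\Pi(Wu)$ vanishes.

\medskip

The function $e_\xi$ is $\Gamma$-periodic exactly when $\xi\in\Lambda:=\Gamma/\eta$. Let $G$ be the operator on $\ell^2(\Lambda)$ with matrix $G(\xi,\xi'):=\phi_{\xi'}(\xi)$. Let $P$ be the orthogonal projection onto $(\ker G)^\perp$. The Fourier coefficients of real functions are the fixed points of $(Jc)(\xi):=\overline{c(-\xi)}$. We set $G':=JGJ$ and $P':=JPJ$. Finally, with $\jb\xi:=(1+|\xi|^2)^{1/2}$, we use the weights and the norm
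\[
w_\mu(\xi):=e^{\epsilon|\xi|}\jb\xi^{1-2\mu}\;,\qquad\|c\|:=\sum_{\xi\in\Lambda}w_0(\xi)|c(\xi)|\;.
\]

\begin{lemma}\label{lem:gram}
\begin{itemize}
\item[(i)] $G\geqslant0$ has closed range, and restriction to $\Lambda$ is an isomorphism of $\Ran\Pi$ onto $\Ran P$. For small $\epsilon\in(0,\frac14]$, the operators $P$, $P'$ and the pseudo-inverse $G^+$ are bounded for $\|\cdot\|$.
\item[(ii)] For $\gamma\in\Gamma$ the sequence $g_\gamma(\xi):=\phi_\xi(\gamma/2)$ is real, and
\begin{equation}\label{eq:poisson}
GG'\;=\;G'G\;=\;\frac\eta2\sum_{\gamma\in\Gamma}|g_\gamma\rangle\langle g_\gamma|\;.
\end{equation}
\item[(iii)] Let $\varepsilon(\xi):=1$ on $2\Lambda$ and $\varepsilon(\xi):=-1$ elsewhere. The sequences
\[
b_\gamma(\xi):=\varepsilon(\xi)\,e^{-(\eta/2-1)|\xi|^2}\cosh(\gamma\bar\xi)\;,\qquad\gamma\in\Gamma\;,
\]
satisfy $Jb_\gamma=b_\gamma$, $Gb_\gamma=0$ and $b_\gamma(0)=1$. They span an infinite-dimensional space.
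\end{itemize}
\end{lemma}
\proof
(i) A lattice is a sampling set for $\Ran\Pi$ if its cell has area less than $\pi/2$ \cite{Lyu,SW}. This applies to $\Lambda$, whose cell has area $\pi/\eta$. So the restriction map is bounded and bounded below, and its product with its adjoint is $\frac2\pi G$. In particular $0$ is not an accumulation point of the spectrum of $G$. Thus $P$ and $G^+$ are contour integrals of the resolvent of $G$. Since $|G(\xi,\xi')|=e^{-|\xi-\xi'|^2}$, the Combes--Thomas argument shows that their matrices decay exponentially off the diagonal.

(ii) One has ${\rm Im}(\gamma\bar\xi)\in\pi\Z$, so $g_\gamma(\xi)=e^{\gamma\bar\xi-|\xi|^2-|\gamma|^2/4}$ is real. The matrix of $G'$ is the complex conjugate of that of $G$. Poisson summation gives
\begin{align*}
(GG')(\xi,\xi')\;&=\;e^{-|\xi|^2-|\xi'|^2}\sum_{\zeta\in\Lambda}e^{2(\xi+\xi')\bar\zeta-2|\zeta|^2}\\
&=\;\frac\eta2\,e^{-|\xi|^2-|\xi'|^2}\sum_{\gamma\in\Gamma}e^{(\xi+\xi')\bar\gamma-|\gamma|^2/2}\;.
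\end{align*}
This is the right-hand side of \eqref{eq:poisson}. It is self-adjoint, so $G$ and $G'$ commute.

(iii) The sequences $b_\gamma$ are real and even. The Weierstrass function $\sigma$ of $\Lambda$, multiplied by a suitable $e^{cz^2}$, has modulus comparable to $e^{\eta|z|^2/2}\,{\rm dist}(z,\Lambda)$, and its derivative at $\xi\in\Lambda$ is $\varepsilon(\xi)e^{\eta|\xi|^2/2}$. The residue theorem for $g/\sigma$ gives Perelomov's identity \cite{Per}
\[
\sum_{\xi\in\Lambda}\varepsilon(\xi)\,e^{-\eta|\xi|^2/2}\,g(\xi)\;=\;0
\]
for every entire $g$ of exponential type. Its complex conjugate yields $Gb_\gamma=0$. A non-zero function of exponential type cannot vanish on a lattice, so the $b_\gamma$ are linearly independent apart from $b_\gamma=b_{-\gamma}$.
\qed

\medskip

Identity \eqref{eq:poisson} is an instance of the duality theory of Gabor frames \cite{Jan}. The projection $P$ is of the kind studied by Boca in rotation algebras \cite{Boc}.

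\proof[Proof of Theorem \ref{thm:flex}]
Let $\mathcal V$ be the real span of the functions $\sum_\xi b_\gamma(\xi)e_\xi$. These are real-analytic and have mean $1$. The space $\mathcal V$ contains no non-zero constant, because $G$ has no zero column. Let $b$ be a real combination of the $b_\gamma$ with small norm $\delta:=\|b\|$, and let $\mu:=b(0)$. We look for the potential in the form
\[
W\;=\;\sum_{\xi\in\Lambda}\jb\xi^{2\mu}c(\xi)\,e_\xi\;,\qquad c\in\mathcal B:=\{c\;|\;Jc=c,\ c(0)=\mu,\ \|c\|\leqslant2\delta\}\;.
\]
Every such $W$ is real-valued and real-analytic, with $\E[W]=\mu$. We use the norms $\|\cdot\|_\sigma$, the operator $\mathcal G$ and the function $u_0=\jb z^{-2\mu}$ of Lemma \ref{lem:spaces}. Constants depend only on $\Gamma$.

\smallskip

\emph{Step 1: the equation modulo $\Ran\Pi$.} Consider the linear equation
\[
u_1\;=\;-\,\mathcal G\big(Wu_1+(W-\mu)u_0+(\D\bar\partial u_0+\mu u_0)\big)\;.
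\]
By Lemma \ref{lem:spaces}, the operator $\mathcal GW$ has norm at most $C\delta$ for $\|\cdot\|_{1/2}$, and the remaining terms have norm at most $C\delta$. So for small $\delta$ there is a unique solution. It satisfies $\|u_1\|_{1/2}\leqslant C\delta$, and it is Lipschitz in $c\in\mathcal B$ with constant $C$. The function $u:=u_0+u_1$ solves
\begin{equation}\label{eq:mod}
\D\bar\partial u+Wu\;=\;f\;,\qquad f:=\Pi(Wu)\;.
\end{equation}
Let us write
\[
\tfrac12f|_\Lambda\;=\;Gc+\mathcal N(c)\;.
\]
Then $\mathcal N(c)\in\Ran P$, and $2\mathcal N(c)$ is the restriction to $\Lambda$ of
\[
\sum_\xi c(\xi)\,\Pi\big(e_\xi(\jb\xi^{2\mu}u_0-1)\big)+\Pi(Wu_1)\;.
\]
By Lemma \ref{lem:spaces}(ii) and (iv), $\|\mathcal N(c)\|\leqslant C\delta^2$, and $\mathcal N$ has Lipschitz constant at most $C\delta$ on $\mathcal B$.

\smallskip

\emph{Step 2: the choice of a real potential.} We would like to solve $Pc=n$, where $n:=-G^+\mathcal N(c)$. The constraint $Jc=c$ makes this equation overdetermined, so we first solve a part of it. For $n\in\Ran P$ set
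\[
\mathcal R_0n:=(1+J)\big(1-\tfrac12P'\big)n\;,\qquad\mathcal Rn:=\mathcal R_0n-(\mathcal R_0n)(0)\,b_0\;.
\]
Then $\mathcal Rn$ is fixed by $J$ and vanishes at $0$. Since $P$ and $P'$ commute and $PJ=JP'$,
\begin{equation}\label{eq:R}
P\mathcal Rn-n\;=\;\tfrac12(JP'n-P'n)\;.
\end{equation}
For small $\delta$, the map $c\mapsto b-\mathcal RG^+\mathcal N(c)$ is a contraction of $\mathcal B$. Let $c$ be its fixed point. Then $\|c-b\|\leqslant C\delta^2$. By \eqref{eq:R}, the residual $r:=Pc-n$ satisfies
\[
r\in\Ran PP'\;,\qquad Jr=-r\;,\qquad\tfrac12f|_\Lambda=Gr\;.
\]
By Lemma \ref{lem:gram}(i), $f=2\sum_\xi r(\xi)\phi_\xi$. In particular $\|f\|_{L^2}\leqslant C\|r\|_{\ell^2}$ and $f(\gamma/2)=2\langle g_\gamma,r\rangle$. The operator $GG'$ is bounded below on $\Ran PP'$, and $g_{-\gamma}(-\xi)=g_\gamma(\xi)$. Hence \eqref{eq:poisson} and $Jr=-r$ give
\begin{equation}\label{eq:anti}
\|r\|_{\ell^2}^2\;\leqslant\;C\sum_{\gamma\in\Gamma}|f(\gamma/2)|^2\;,\qquad\overline{f(-\gamma/2)}=-f(\gamma/2)\;.
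\end{equation}

\smallskip

\emph{Step 3: self-adjointness removes the residual.} The function $\psi:=e^{-|z|^2/2}u$ is a Schwartz function, and $(a^*a+W)\psi=e^{-|z|^2/2}f$ by \eqref{eq:mod}. Define
\begin{align*}
\ell(\gamma)\;&:=\;\frac2\pi\,\jb{\gamma/2}^{2\mu}e^{|\gamma|^2/4}\,\big\langle t_\gamma\psi,(a^*a+W)\psi\big\rangle\\
&\phantom{:}=\;\frac2\pi\int\overline{\phi_{\gamma/2}(z)}\;\jb{\gamma/2}^{2\mu}\,\overline{u(z-\gamma)}\;f(z)\dd A(z)\;.
\end{align*}
Since $a^*a+W$ is self-adjoint and commutes with $t_\gamma=t_{-\gamma}^*$, we have $\overline{\ell(-\gamma)}=\ell(\gamma)$. From $u_0=\jb z^{-2\mu}$ and $|u_1|\leqslant C\delta\jb z^{-1/2}$ it follows that
\[
\big|\jb{\gamma/2}^{2\mu}u(z-\gamma)-1\big|\;\leqslant\;C\delta\,\jb{z-\gamma/2}\;.
\]
Moreover $\frac2\pi\langle\phi_{\gamma/2},f\rangle=f(\gamma/2)$ and $|\phi_{\gamma/2}(z)|=e^{-|z-\gamma/2|^2}$. The Cauchy--Schwarz inequality then gives
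\[
\sum_{\gamma\in\Gamma}|\ell(\gamma)-f(\gamma/2)|^2\;\leqslant\;C\delta^2\|f\|_{L^2}^2\;\leqslant\;C\delta^2\|r\|_{\ell^2}^2\;.
\]
The sequences $\ell(\gamma)$ and $f(\gamma/2)$ have opposite symmetries. With \eqref{eq:anti} we obtain $\|r\|_{\ell^2}\leqslant C\delta\|r\|_{\ell^2}$. So $r=0$ for small $\delta$, and $(a^*a+W)\psi=0$.

Finally, $u=(1+o(1))|z|^{-2\mu}$ at infinity and $\|W-\sum_\xi b(\xi)e_\xi\|_\infty\leqslant C\delta^2$. The theorem follows by choosing $b$ with $4\sum_\xi b(\xi)e_\xi=tV_0$.
\qed

\section{Relation with the Liouville equation}\label{sec:liou}

We need the following existence theorem, due to Troyanov \cite{Tro} for $\varrho<8\pi$ and to Bartolucci, De Marchis and Malchiodi \cite{BDM} in the supercritical range. Let $X$ be a flat torus and let $\alpha>0$. Suppose that $\varrho>0$ is not of the form $8\pi j$ or $8\pi(j+\alpha)$ with $j\in\N$. Then the equation
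\[
-\Delta\varphi\;=\;\varrho\Big(\frac{e^\varphi}{\int_Xe^\varphi}-\frac1{|X|}\Big)-4\pi\alpha\Big(\delta_0-\frac1{|X|}\Big)
\]
has a solution which is smooth away from $0$, and for which $\varphi_0:=\varphi-2\alpha\log|z|$ is continuous at $0$.

\proof[Proof of Theorem \ref{thm:liou}]
Take $X=\C/\Gamma$ and $\varrho=4\pi(\eta+\alpha)$. This value is allowed because $\eta\pm\alpha\notin2\Z$. Add a constant to $\varphi$ so that $\int_Xe^\varphi=\pi(\eta+\alpha)$. Then
\begin{equation}\label{eq:liou}
\partial\bar\partial\varphi+e^\varphi=1\qquad\text{on }\C\setminus\Gamma\;.
\end{equation}
Set $W:=-e^\varphi$, so that $\E[W]=-1-\alpha/\eta$. This corresponds to a potential of mean zero and to the energy in the statement. Near $0$ one has $W=-|z|^{2\alpha}e^{\varphi_0}$ and $\partial\bar\partial\varphi_0=1+W$. By elliptic regularity, $W$ is real-analytic if $\alpha\in\N$. Otherwise it is $C^l$ for $l<2\alpha$. It is then not $C^\infty$, because a smooth function of constant sign can vanish to finite order only if this order is an even integer.

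Let $g$ satisfy $ag=0$ and vanish on $\Gamma$. Define
\[
\psi\;:=\;W^{-1}a^*(Wg)\;=\;a^*g-(\partial\varphi)\,g\;.
\]
By \eqref{eq:liou}, $a\psi=(1-\partial\bar\partial\varphi)g=-Wg$ outside $\Gamma$. Hence $(a^*a+W)\psi=0$ there. Since $\partial\varphi=\alpha/z+O(1)$ near $0$, the function $\psi$ is bounded near the lattice points, and these singularities are removable. The map $g\mapsto\psi$ is injective and preserves Bloch boundary conditions. In each Floquet fiber $\ker a$ has dimension $p$, and vanishing on $\Gamma$ imposes at most $q$ conditions. Therefore $E$ is an eigenvalue, and $\rho(E)\geqslant1-1/\eta$.

We conclude with Theorem \ref{thm:rigid}. If $\alpha\in\N$, case (i) would require both $\eta>2$ and $\rho(E)<1/2$, which is impossible. So $\rho(E)=1$. If $\alpha\notin\N$, case (ii) gives $\rho(E)\leqslant1-1/\eta$, because $V$ is not smooth. Case (i) gives $\eta\geqslant2$, and again $\rho(E)\leqslant1/2\leqslant1-1/\eta$.
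\qed

\appendix

\section{Technical results}\label{app}

\subsection{An averaging lemma}
We use the notation of Section \ref{sec:eff}.

\begin{lemma}\label{lem:av}
Let $f\in L^1_{\rm loc}(\mathcal U)$ and $\tau\in\R$. Suppose that for almost every $\kappa\in F$, in the sense of distributions in $\lambda$,
\[
\partial_\lambda\partial_{\bar\lambda}f\;\geqslant\;\re\partial_\lambda b-C|k|^{-4}\;,\qquad\text{where }\;|b-\tau\lambda/2|\leqslant C|k|^{-1}\;.
\]
Then $\Av_R[f]\geqslant\frac12\tau R^2-C'\log R$ for almost all large $R$.
\end{lemma}
\proof
Regard $b_1:=b-\tau\lambda/2$ as a vector field in the $k$-plane. The hypothesis says that $\Delta_k(f-\frac12\tau|k|^2)\geqslant2\,{\rm div}\,b_1-4C|k|^{-4}$. Average over $\kappa$ and over the angle, and set $g(t):=\Av_{e^t}[f]-\frac12\tau e^{2t}$. Then $g''\geqslant\omega'-4Ce^{-2t}$ for a function $\omega$ with $|\omega|\leqslant2C$. So $g-\int^t\omega+Ce^{-2t}$ agrees almost everywhere with a convex function, and it is bounded below by an affine function.
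\qed

\subsection{Weighted spaces}
We use the notation of Section \ref{sec:flex}. Let $\Op(\chi)$ be the Fourier multiplier defined by $\Op(\chi)e_\xi=\chi(\xi)e_\xi$. Fix $\chi_0\in C_c^\infty(\C)$ whose translates by $n\in\Z+i\Z$ sum to $1$, and set $\Box_n:=\Op(\chi_0(\cdot-n))$. Fix also $\chi\in C_c^\infty(\C)$, equal to $1$ near $0$ and with support disjoint from $\Lambda\setminus\{0\}$, and set $\Box:=\Op(\chi)$. For $|\mu|\leqslant\frac1{10}$ and $|\sigma|\leqslant1$ let
\[
|f|_\sigma:=\sup_z\jb z^\sigma|f(z)|\;,\qquad\|f\|_\sigma:=\sum_nw_\mu(n)\,|\Box_nf|_\sigma\;.
\]
The functions with $\|f\|_\sigma<\infty$ form a Banach space (a weighted modulation space). They are smooth, and all their derivatives are $O(\jb z^{-\sigma})$.

\begin{lemma}\label{lem:spaces}
The following bounds hold uniformly in $\mu$ and $\sigma$.
\begin{itemize}
\item[(i)] $\|e_\xi f(\cdot-\zeta)\|_\sigma\leqslant Cw_\mu(\xi)\jb\zeta\|f\|_\sigma$ for all $\xi,\zeta\in\C$.
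\item[(ii)] $\|\Pi f\|_{L^2}+\sum_{\xi\in\Lambda}w_0(\xi)|\Pi f(\xi)|\leqslant C\|f\|_{2\mu}$.
\item[(iii)] There is a linear operator $\mathcal G$ with $\D\bar\partial\,\mathcal Gf=f-\Pi f$ and
\[
\|\mathcal Gf\|_{1/2}\;\leqslant\;C\big(\|f\|_{-1/2}+|\Box f|_{1/2}\big)\;.
\]
\item[(iv)] The function $u_0:=\jb z^{-2\mu}$ satisfies $\|u_0\|_{2\mu}\leqslant C$ and $\|\D\bar\partial u_0+\mu u_0\|_{1/2}\leqslant C|\mu|$. For $\xi\in\Lambda\setminus\{0\}$ one has $|\Box(e_\xi u_0)|_{1/2}\leqslant C$. For all $\xi,\xi'\in\Lambda$,
\[
\big|\Pi\big(e_\xi(\jb\xi^{2\mu}u_0-1)\big)(\xi')\big|\;\leqslant\;C|\mu|\,e^{-2\epsilon|\xi-\xi'|}\;.
\]
\end{itemize}
\end{lemma}
\proof
A multiplier with bounded derivatives, supported in a disc of fixed radius, has a rapidly decreasing kernel. It is therefore bounded for $|\cdot|_\sigma$, uniformly in the center of the disc. This fact and $w_\mu(\xi+\xi')\leqslant Cw_\mu(\xi)w_\mu(\xi')$ prove (i).

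(ii) The Gaussian $\phi_\xi=e_\xi\,e^{-|z-\xi|^2}$ is concentrated at position $\xi$ and at frequency $\xi$. Inserting a slightly wider cutoff in $\langle\phi_\xi,\Box_nf\rangle$, one finds for some $c>0$ and all $\xi\in\C$
\[
|\Pi\Box_nf(\xi)|\;\leqslant\;Ce^{-c|\xi-n|^2}\jb\xi^{-2\mu}\,|\Box_nf|_{2\mu}\;.
\]
Since $w_0(\xi)\jb\xi^{-2\mu}=w_\mu(\xi)$, the claim follows by summation.

(iii) Define
\begin{align*}
(Kf)(z)\;&:=\;-\frac1\pi\int\frac{\phi_w(z)}{\bar z-\bar w}\,f(w)\dd A(w)\\
&\phantom{:}=\;-\frac1\pi\int\frac{e^{-|\zeta|^2}}{\bar\zeta}\,e_{-\zeta}(z)f(z-\zeta)\dd A(\zeta)\;.
\end{align*}
From $\D\phi_w=2(\bar z-\bar w)\phi_w$ one gets $\D K=1-\Pi$. By (i), $K$ is bounded for every $\|\cdot\|_\sigma$, and so is $\Pi$ for the same reason. We have the identities
\begin{equation}\label{eq:gain}
\bar z\,Kf=\partial Kf+f-\Pi f\;,\qquad z\,\Pi f=-\bar\partial\,\Pi f\;.
\end{equation}
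The commutators of $\Box_n$ with $z$ and $\bar z$ are multipliers of the same type as $\Box_n$. So, at the cost of one derivative, \eqref{eq:gain} gains one power of $\jb z$:
\begin{equation}\label{eq:gain2}
\sum_n\frac{w_\mu(n)}{\jb n}\big(|\Box_nKf|_{1/2}+|\Box_n\Pi f|_{1/2}\big)\;\leqslant\;C\|f\|_{-1/2}\;.
\end{equation}
Now apply $\Box$ to the first identity in \eqref{eq:gain} and use \eqref{eq:gain2}. This gives
\[
|\Box Kf|_{3/2}\;\leqslant\;C\big(\|f\|_{-1/2}+|\Box f|_{1/2}\big)\;.
\]
Since $\bar\partial e_\xi=-\xi e_\xi$, the function
\[
\mathcal Gf\;:=\;\frac1{\pi z}*(\Box Kf)-\Op\Big(\frac{1-\chi(\xi)}\xi\Big)Kf
\]
satisfies $\bar\partial\,\mathcal Gf=Kf$. The second term is estimated by \eqref{eq:gain2}. The first term has its spectrum in the support of $\chi$, and the Cauchy transform of a function which is $O(\jb z^{-3/2})$ is $O(\jb z^{-1/2})$.

(iv) As a function of $(x_1,x_2)$, $u_0$ extends holomorphically to the tube $|{\rm Im}\,x|\leqslant\frac12$. A direct computation gives
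\[
\D\bar\partial u_0+\mu u_0\;=\;\mu\jb z^{-2\mu-2}-\partial\bar\partial u_0\;,
\]
which is $O(|\mu|\jb z^{-2\mu-2})$ in this tube. Shifting the contour of integration produces a factor $e^{-|n|}$ in the estimate of $\Box_n$, and this proves the first two bounds. For $\xi\in\Lambda\setminus\{0\}$, the symbol $\chi(\cdot+\xi)$ vanishes in a fixed neighborhood of $0$. So $e_{-\xi}\Box(e_\xi u_0)$ is obtained from $\bar\partial u_0=O(\jb z^{-2\mu-1})$ by a uniformly bounded multiplier, which proves the third bound. The last expression equals
\[
\frac2\pi\int e_{\xi-\xi'}(z)\,e^{-|z-\xi'|^2}\big(\jb\xi^{2\mu}u_0(z)-1\big)\dd A(z)\;.
\]
In the tube, the last factor is $O(|\mu|\jb{z-\xi})$. The same shift of contour bounds the integral by $C|\mu|\jb{\xi-\xi'}e^{-|\xi-\xi'|}$, and $\epsilon\leqslant\frac14$.
\qed

\end{document}
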